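# Rigidity of wonderful symmetric varieties and of the Cayley Grassmannian

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Fano wonderful compactification of an adjoint symmetric space is rigid under Fano deformation. We also prove that the Cayley Grassmannian is rigid under smooth projective deformation. This was the last open case among smooth projective symmetric varieties of Picard number one.

## 1. Introduction

We work over $\mathbb C$. Call a Fano manifold $X$ *rigid* if, in every smooth family of Fano manifolds over a connected base with one fibre isomorphic to $X$, all fibres are isomorphic to $X$. In Picard number one this is the same as rigidity under smooth projective deformation. It does not follow from local rigidity, that is, from $H^1(X,T_X)=0$.

To my knowledge, the best previous results for symmetric varieties are these.

* Rational homogeneous spaces of Picard number one are rigid, except $OG(2,7)$ (Hwang–Mok [HM98, HM05]; the exception is due to Pasquier–Perrin [PP]). Products of rigid Fano manifolds are rigid (Li [Li]).
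* Fano wonderful varieties are locally rigid (Bien–Brion [BB, Prop. 4.2]). Answering a question from that paper, Fu and Li [FL] proved that wonderful compactifications of adjoint *groups* are rigid.
* There are six non-homogeneous smooth projective symmetric varieties of Picard number one (Ruzzi [Ru]). Four are rigid by Chen–Fu–Li [CFL], and the double Cayley Grassmannian is rigid by Kim–Park [KP23]. For the sixth, the Cayley Grassmannian $CG\supset G_2/SO_4$, only local rigidity was known [KP19].

**Theorem A.** *Let $G$ be an adjoint semisimple group, $\theta$ an involution, and $X$ the wonderful compactification of $G/G^\theta$. If $X$ is Fano, then $X$ is rigid.*

**Theorem B.** *The Cayley Grassmannian is rigid. Hence all six non-homogeneous smooth projective symmetric varieties of Picard number one are rigid.*

Theorem A is new for all irreducible symmetric spaces of rank at least two other than groups. It includes the varieties of complete quadrics and complete skew forms, as well as the Hermitian and exceptional types.

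**Method.** Kim and Park, following [FL, CFL], first control the central fibre through its variety of minimal rational tangents (VMRT) and a vanishing prolongation. They then pass to a fixed locus, which is a family of toric varieties, and get a contradiction from a finite group acting on its Picard group.

We use the same plan, but here the VMRT may be disconnected, and it may a priori jump or become linearly degenerate. We therefore apply the prolongation idea to the polar part of the canonical connection (§§4–5). Connections attached to a VMRT that is already known to be homogeneous are studied in [HL, Liu]. Fixed loci are then used twice: to exclude a jump for $CG$ (§6), and to finish the proof in arbitrary rank (§7).

## 2. Set-up

### 2.1. Families

By local rigidity, it suffices to show that a Fano manifold $X_0$ which is a limit of copies of $X$ is isomorphic to $X$. In a pluri-anticanonical embedding, $X_0$ lies in the closure of the orbit of $X$ in the Hilbert scheme. Curve selection gives a smooth Fano family $\mathcal X\to\Delta$ with central fibre $X_0$, the restriction of an algebraic family to a disc. It comes with a trivialization $\mathcal X\setminus X_0\cong X\times\Delta^*$ that is meromorphic along $X_0$.

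Put $O=\mathbb C\{t\}$ and $F=O[1/t]$. We freely shrink $\Delta$, replace $t$ by a root, and change the trivialization by elements of $G(F)$. We identify the Picard groups of all fibres, and use the following facts.

**(F1)** *$h^0(X_0,M)=h^0(X,M)$ for every line bundle $M$* (cf. [dFH]). Indeed, $M\sim m(K+\frac1mB)$ with $m\gg0$ and $B\in|M-mK|$ smooth over $\Delta$. Log plurigenera of relatively log smooth klt pairs with big boundary are constant [HMX, Thm. 1.8].

**(F2)** *The nef cones of $X_0$ and $X$ agree* [W09]. So a nef and big $M$ defines a fibrewise birational contraction $\mathcal X\to\mathcal S$, and $M$ descends to a relatively ample line bundle on $\mathcal S$.

**(F3)** *An isomorphism over $\Delta^*$ between two such families extends if it is meromorphic and is a local biholomorphism near one point of the central fibre.* Indeed, it then identifies the relative anticanonical rings (Matsusaka–Mumford).

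**(F4)** *A $k$-dimensional projective variety with an ample $M$ such that $M^k=1$ and $h^0(M)\ge k+1$ is $\mathbb P^k$* [KO].

### 2.2. Symmetric spaces

By [Li] and [FL], we may assume that the symmetric space is irreducible and is not a group. In rank one, $X$ is $\mathbb P^m$, $\mathbb P^m\times\mathbb P^m$, $Gr(2,2m)$ or $E_6/P_1$, all of which are rigid. So assume that the rank is at least two.

Each boundary divisor $D$ of a wonderful $X$ then has $h^0(D)=1$, by [DP, §8] and because no simple restricted root is dominant. By (F1), **the limit of $D$ in $X_0$ is reduced and irreducible.**

Restricted root systems of type $A$ are treated in §8. Until then, $X$ is either wonderful of another type, or $CG$.

Write $H=G^\theta$ and $\mathfrak g=\mathfrak h\oplus\mathfrak p$, and let $o$ be the base point. Let $\nabla$ be the canonical connection of $G/H$. It is torsion-free, and its curvature $R(a,b)c=-[[a,b],c]$ is parallel. Its Ricci tensor is a nonzero multiple of the Killing metric $g$.

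Either $\mathfrak p$ is an irreducible $\mathfrak h$-module, or $\mathfrak p=\mathfrak p^+\oplus\mathfrak p^-$ (the *Hermitian* case). Let $Z\subset\mathbb P(\mathfrak p)$ be the variety of highest weight vectors and $\hat Z$ its cone. In the Hermitian case $Z=Z^+\sqcup Z^-$. For $0\ne v\in\hat Z$, the geodesic $s\mapsto\exp(sv)o$ is a closed affine line in $G/H$. Let $C_v$ be its closure in $X$.

*The rational curves of least anticanonical degree through $o$ are exactly the $C_v$.* For wonderful $X$ this follows from the classification of minimal families by Brion, Kim and Perrin [BKP]. The variety $CG$ is a linear section of $Gr(3,7)$ [Ma], and the rank one tensors in $T_oCG$ form $\hat Z$. The line tangent to a highest weight vector $v$ is stable under a maximal torus of $H$, so it equals $C_v$ by equivariance of $\exp$.

The wonderful compactification of $G_2/SO_4$ is not Fano (see [BKP]). Apart from two special cases, the remaining possibilities for $Z$ are as follows, with each product embedded by $\mathcal O(1,\dots,1)$.

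| Type | $Z$ |
|---|---|
| BDI, $4\le p\le q$ | $Q^{p-2}\times Q^{q-2}$ |
| CII, $2\le p\le q$ | $\mathbb P^{2p-1}\times\mathbb P^{2q-1}$ |
| EI, EV, EVIII | $LG(4,8)$, $Gr(4,8)$, $D_8/P_8$ |
| FI, EII, EVI, EIX | $\mathbb P^1$ times $LG(3,6)$, $Gr(3,6)$, $D_6/P_6$, $E_7/P_7$ |
| Hermitian | two copies of a Segre variety, a quadric, a Veronese variety, $Gr(2,m)$, $D_5/P_5$ or $E_6/P_1$ |

Write $S^i=\mathrm{Sym}^i\mathbb C^2$. In the two special cases there is a space $B$ with a nondegenerate form $h$ such that
$$\mathfrak p=S^\ell\otimes B,\qquad \hat Z=\{z^\ell\otimes b: h(b,b)=0\},\qquad g(z^\ell\otimes b,w^\ell\otimes b')=(z\wedge w)^\ell h(b,b').\tag{1}$$

* **(C)** $X=CG$. Here $\ell=3$, $\dim B=2$, and $h$ is symplectic.
* **(Q)** $G/H=SO_{q+3}/S(O_3\times O_q)$ with $q\ge4$. Here $\ell=2$, $\dim B=q$, and $h$ is symmetric.

**Lemma 2.1.** *If $v\in\hat Z$ and $w\in T_v\hat Z=[\mathfrak h,v]$, then $R(w,v)v=0$.*

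*Proof.* We need $(\operatorname{ad}v)^3\mathfrak h=0$. In the Hermitian case this follows from the grading of $\mathfrak g$. Otherwise let $v$ have highest weight $\lambda$. If $(\operatorname{ad}v)^3|_{\mathfrak h}\neq0$, it is a highest weight vector of weight $3\lambda$ in $\mathfrak h^*\otimes\mathfrak p$, so $2\lambda$ is a root of $\mathfrak h$. Then $\mathfrak p$ is the standard module of a factor $\mathfrak{sp}_{2m}$, which has no invariant symmetric form. This is a contradiction. ∎

## 3. Limits of minimal curves

Let $d$ be the least anticanonical degree of a rational curve through $o$. Rational curves of bounded degree through a general point of $X_0$ are free, so they deform to curves through general points of nearby fibres. Hence none has degree less than $d$, and curves of degree $d$ through such a point cannot break.

Let $\Omega\subset\mathcal X$ be a small neighbourhood of a general point of $X_0$, disjoint from the closure of the boundary. As in [HM98, Prop. 4], the rational curves of degree $d$ in the fibres, with a marked point in $\Omega$, form a smooth projective family $\mathcal K\to\Omega$.

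Let $L$ be the line bundle of cotangent lines at the marked points. By Kebekus [Ke, Thms. 3.3, 3.4], the curves are immersed at the marked point, and the tangent map $\tau:K_y\to\mathbb P(T_yX_0)$ is finite for $y\in\Omega\cap X_0$. So $L$ is relatively ample.

Given such a $y$, choose a section $\sigma$ through it and arrange that $\sigma(t)=o$ for $t\ne0$. Then
$$\Lambda=\sigma^*T_{\mathcal X/\Delta}\subset\mathfrak p(F)$$
is an $O$-lattice with $\Lambda/t\Lambda=T_yX_0$. The family $\mathcal K_\sigma\to\Delta$ has general fibre $Z$ and central fibre $K_y$.

**Lemma 3.1.** *Outside cases* (C) *and* (Q), *$(K_y,L)\cong(Z,\mathcal O(1))$. In those two cases there is a vector bundle $\mathcal B$ on $\mathbb P^1\times\Delta$, extending the trivial bundle with fibre $B$, with the following properties.*

* *In case* (C), *$\mathcal K_\sigma=\mathbb P(\mathcal B)$ and $\mathcal B_0=\mathcal O(k)\oplus\mathcal O(-k)$ with $0\le k\le2$.*
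* *In case* (Q), *$\mathcal K_\sigma\subset\mathbb P(\mathcal B)$ is a bundle of smooth quadrics and $\mathcal B_0=\mathcal O(1)^j\oplus\mathcal O^m\oplus\mathcal O(-1)^j$.*

*In both cases $L^{-1}$ is the tautological subbundle of $\mathcal B(-\ell)$.*

*Proof.* Limits of lines of $Z$ are irreducible, since they have $L$-degree one. We use the following observation from [BSW]. Suppose that $D$ is nef on a closed set $Y\subset K_y$ and has degree zero on a proper family of lines. Then $D$ is nef on the union of the lines of the family that meet $Y$. Indeed, on a ruled surface formed by such lines, $D$ is numerically a multiple of a fibre, so it has the same sign on all horizontal curves.

Suppose a component of $Z$ is $\prod Z_i$, with factors of Picard number one and $L=\sum L_i$. Every point is reached from a given one by a chain of lines in the direction of $Z_i$, followed by a chain in the other directions. By properness the same holds in the limit. Applying the observation to $\pm(L-L_i)$ shows that $L_i\equiv L$ on the locus of the first chains. Applying it to $L_i$ then shows that $L_i$ is nef everywhere. So the limit is Fano, and it is isomorphic to $\prod Z_i$ by [Li] and Hwang–Mok. Components of Picard number one are covered by Hwang–Mok directly.

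In cases (C) and (Q), let $L_1$ be the class of a fibre of $Z\to\mathbb P^1$. The limit of a fibre is connected by lines of $L_1$-degree zero. So $L_1$ is numerically trivial on this effective divisor, and is therefore nef. Moreover $4L_1-K=2L$ in case (C), and $(2q-6)L_1-K=(q-2)L$ in case (Q). The base point free theorem gives a morphism $\mathcal K_\sigma\to\mathbb P^1\times\Delta$. Its general fibre over $t=0$ is a line, respectively a smooth quadric [KO].

The direct image of $L$ is reflexive, hence locally free. Call its dual $\mathcal B(-\ell)$. In case (Q), the discriminant of the image of $\mathcal K_\sigma$ in $\mathbb P(\mathcal B)$ has no zeros in codimension one, hence no zeros. In both cases $\mathcal K_\sigma$ and its image agree outside codimension two, compatibly with the polarizations, so they are isomorphic.

Finally, $\mathcal B_0$ is self-dual. A summand $\mathcal O(k)$ with $k>0$ is isotropic, so it gives a curve in $K_y$ of degree $\ell-k$. Thus $k<\ell$. ∎

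## 4. The polar part of the connection

By Lemma 3.1, $L$ is very ample on $K_y$ and $H^1(K_y,L)=0$. So the spaces $H^0(K_y,L)^*$ form a vector bundle $\mathcal E$ on $\Omega$, which contains the cones $\hat K_y$ over the $K_y$. The tangent map is induced by a holomorphic bundle map
$$e:\mathcal E\to T_{\mathcal X/\Delta},$$
which is an isomorphism for $t\neq0$. At $t=0$ its kernel meets $\hat K_y$ only in $0$. Its image is the distribution $W$ on $X_0$ spanned by the VMRT.

**Lemma 4.1.** *If $W$ is integrable, then $W=T_{X_0}$.*

*Proof.* Otherwise chains of general curves of $\mathcal K$ stay in the leaves of a proper foliation. The quotient by such chains [Ko, IV.4.17] then gives a nonconstant rational function that is constant on general curves of $\mathcal K$ (cf. [HM98, Prop. 13]).

General free curves avoid the base locus of the corresponding pencil, so its class $M$ has $M\cdot C_v=0$ for all $v$. By (F1), $h^0(X,M)\ge2$. The ratio of two independent sections is constant on the translates of the $C_v$ through a general point of $X$. Since $\hat Z$ spans $\mathfrak p$, this ratio is constant, a contradiction. ∎

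Transport $\nabla$ to $\mathcal E$ by $e$. In a holomorphic frame of $\mathcal E$, write
$$\nabla_{e(a)}b=e(a)\cdot b+\omega(a)b,$$
where $\omega\in\operatorname{Hom}(\mathcal E,\operatorname{End}\mathcal E)$ is meromorphic along $t=0$. Suppose that $\omega$ has a pole of order $r>0$, and put $A=(t^r\omega)|_{t=0}$. This is a tensor, and it is nonzero at a general $y$.

**Proposition 4.2.** *At such a point $y$:*

1. *each $A(a)$ lies in the Lie algebra $\mathfrak{aut}(\hat K_y)$ of the linear automorphism group of the cone;*
2. *$e(A(a)b)=e(A(b)a)$ for all $a,b$;*
3. *$A(v)$ annihilates $T_v\hat K_y$ for general $v$ in each component of $\hat K_y$.*

If $e$ were injective, the first two properties would say that $A$ lies in the first prolongation of $\mathfrak{aut}(\hat K_y)$.

*Proof.* (1) Parallel transport preserves the cones. So the vector field $(e(a),-\omega(a)v)$ on $\mathcal E$ is tangent to the family of cones. Multiply by $t^r$ and put $t=0$.

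(2) For frame vectors $a,b$, torsion-freeness gives $e(\omega(a)b-\omega(b)a)=[e(a),e(b)]$. The right side is holomorphic.

(3) For $t\ne0$, each curve of $\mathcal K$ has exactly one point on the boundary. No curve of $\mathcal K$ lies in the closure of the boundary. So the closure of this section of the universal curve is finite over the manifold $\mathcal K$, and is therefore a section. It is disjoint from the marked section.

Hence each nonzero $v$ in the family of cones determines a parametrized curve $f_v(s)$, with the marked point at $0$, the boundary point at $\infty$, and $f_v'(0)=e(v)$. It depends holomorphically on $v$, also at $t=0$. For $t\neq0$ it is the geodesic with initial velocity $e(v)$.

Extend $v$ and $w\in T_v\hat K_y$ along $\sigma$. Differentiating $f_v$ in the direction $w$ gives a field $J(s)$ along $f_v$, holomorphic in $(s,t)$, with $J(0)=0$. For $t\ne0$ it is a Jacobi field. By Lemma 2.1,
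$$J(s)=s\,e(w(s)),$$
where $w(s)$ is the parallel transport of $w$.

The vector $w(s)$ is tangent to the cone at the velocity vector of $f_v$. Since $\tau$ is generically immersive, $e$ is injective on these tangent spaces near $(s,t)=(0,0)$. So $w(s)$ is holomorphic there. Then $\omega(v)w=-w'(0)$ is holomorphic, and $A(v)w=0$. ∎

## 5. The connection extends

**Theorem 5.1.** *Near a general point of $X_0$, the map $e$ is an isomorphism, and $\nabla$ and $g$ are holomorphic.*

We show below that $A=0$ at a general $y$, so that $\omega$ has no pole. Then $W$ is integrable, by the identity in the proof of Proposition 4.2(2). Lemma 4.1 shows that $e$ is an isomorphism. Thus $\nabla$ is holomorphic, and so is its Ricci tensor. This proves the theorem.

### 5.1. The case $K_y\cong Z$, with $Z$ connected

**Lemma 5.2.** *Let $\hat Z$ be the highest weight cone in a nontrivial irreducible module, and $0\neq v\in\hat Z$. An element of $\mathfrak{aut}(\hat Z)$ that annihilates $T_v\hat Z$ is zero.*

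*Proof.* The algebra $\mathfrak{aut}(\hat Z)$ is reductive, and its centre consists of scalars. The annihilator of $T_v\hat Z$ is stable under a Borel subalgebra fixing $[v]$. If nonzero, it contains a nonzero scalar or the highest root vector $e_\beta$ of a simple factor. But scalars do not annihilate $v$, and $e_\beta e_{-\beta}v\ne0$. ∎

By Proposition 4.2, $A(v)=0$ for general $v\in\hat K_y$. Hence $A=0$.

### 5.2. The Hermitian case

Here $K_y=K_y^+\sqcup K_y^-$ and $\mathcal E=\mathcal E^+\oplus\mathcal E^-$. Lemma 5.2 gives $A(\mathcal E^\pm)\mathcal E^\pm=0$. It remains to treat the mixed terms.

Let $G/P^\pm$ be the two compact Hermitian symmetric spaces associated with $G/H$. The variety $X$ maps birationally onto $S=G/P^+\times G/P^-$ or, when $P^+$ and $P^-$ are conjugate, onto $S=\mathrm{Sym}^2(G/P^+)$. Let $M$ be the line bundle induced by $\mathcal O(1,1)$, and let $\mathcal X\to\mathcal S$ be its contraction.

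Opposite points are not collinear in rank at least two, so the curves of $M$-degree one through $o$ are exactly the $C_v$. By freeness, the rational curves of $M$-degree one through $y$ are exactly those of $K_y$.

Take general $v\in\hat K_y^+$ and $w\in\hat K_y^-$, and extend them along $\sigma$. For $t\ne0$, the product of the two corresponding lines gives a map $\mathbb P^1\times\mathbb P^1\to S$ with $M^2=2$. Let $\rho(s,t)$ be its ruling of type $-$, marked at $f_v(s)$. This defines a meromorphic map from $\mathbb P^1\times\Delta$ to the proper space of pointed rational curves of degree one in the fibres of $\mathcal S$. Near $(0,0)$ it is a meromorphic map to $\mathcal K^-$.

*Claim: this map to $\mathcal K^-$ is holomorphic at $(0,0)$.*

Suppose not, and resolve the indeterminacies. Each component of the new central fibre carries a ruled surface mapping to $S_0$. The numbers $M^2\ge0$ of these surfaces, counted with multiplicities, add up to $2$. Some exceptional component maps nontrivially to $K_y^-$, so it contributes at least $1$.

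Let $R$ be the ruled surface over the strict transform of $\mathbb P^1\times\{0\}$. Its marked section maps onto the curve $[v]\in K_y^+$, while its general fibres are of type $-$. So its image is a surface, and therefore $M^2=1$ on $R$.

Since $M$ is nef and has degree one on the fibres, $R\cong\mathbb F_1$ and $R\to S_0$ factors through $\mathbb P^2$. The marked section and the fibre over $s=0$ become two lines through a point over $y$. The pencil of lines through that point connects $K_y^+$ to $K_y^-$ inside $K_y$. This contradiction proves the claim.

The two distributions defined by $\mathfrak p^\pm$ are parallel, and $\nabla$ is torsion-free. So the direction of $\rho(s,t)$ is parallel along $f_v$. The claim therefore gives $A(v)w\in\mathbb Cw$, and symmetrically $A(w)v\in\mathbb Cv$. As $\tau$ is finite, $e(v)$ and $e(w)$ are independent. Proposition 4.2(2) now gives $A(v)w=A(w)v=0$. Hence $A=0$.

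### 5.3. Scrolls

Consider cases (C) and (Q) with $\mathcal B_0$ nontrivial. Put $E=\mathcal B_0(-\ell)$. This is a subbundle of $\mathcal E_y\otimes\mathcal O_{\mathbb P^1}$, and all its summands have negative degree. Let $E^+\subset E$ come from the positive summands of $\mathcal B_0$.

**Lemma 5.3.** *Suppose that $\mathcal B_0=\mathcal O(k)^j\oplus\mathcal O(-k)^j$ with $k>0$, and that $e$ is injective on $E^+_z\oplus E^+_w$ for general $z,w\in\mathbb P^1$. Then $A=0$.*

*Proof.* Let $v\in E_z$ be a general point of the cone, and let $\zeta$ be an affine coordinate centred at $z$. The element $A(v)$ preserves the fibration over $\mathbb P^1$. So it acts on $E=\bigoplus\mathcal O(-d_i)$ as $\xi+\mu$, with $\xi\in\mathfrak{sl}_2$ and $\mu\in\operatorname{End}E$.

By Proposition 4.2(3), $\xi=c\,\zeta^2\partial_\zeta$. The vertical part of $\xi+\mu$ is then $\mu(\zeta)-c\zeta D$, where $D=\operatorname{diag}(d_i)$. The endomorphism $\mu(0)$ preserves the cone in $E_z$ and annihilates its tangent space at $v$. So $\mu(0)=0$ by Lemma 5.2.

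Next, Proposition 4.2(3) gives $(\mu'(0)-cD)v=0$. Since $\mu'(0)$ is strictly triangular and all $d_i>0$, we get $c=0$. The diagonal blocks of $\mu$ are constant, so they vanish. Thus $A(v)E_w\subset E_w^+$ for all $w$.

Now take a general point $v'\in E_w$ of the cone. The vectors $A(v)v'\in E^+_w$ and $A(v')v\in E_z^+$ have the same image under $e$, so both vanish. Hence $A=0$. ∎

In case (C) the hypothesis holds because $\tau$ is finite. In case (Q) it follows from the next lemma, which completes the proof of Theorem 5.1.

### 5.4. Case (Q)

Since $\mathcal K_\sigma$ is a bundle of smooth quadrics, $h$ equals $t^\kappa$ times an everywhere nondegenerate form on $\mathcal B$, for some $\kappa\in\mathbb Z$.

**Lemma 5.4.** *If $j>0$, then $m=0$, $\kappa<0$, and $e$ is injective on $E_z^+\oplus E_w^+$ for $z\ne w$.*

*Proof.* **Step 1: a normal form.** We have $H^1(\mathcal B_0)=H^1(\mathcal B_0^*)=0$, so the summand $\mathcal O^m$ lifts to a summand of $\mathcal B$. Since $H^1(\mathcal B_0(1))=0$, its complement is an extension of $\mathcal O(1)^j$ by $\mathcal O(-1)^j$. The extension class is a matrix over $O$, invertible over $F$ and zero modulo $t$. Put it in Smith form $\operatorname{diag}(t^{a_i})$, with $a_i>0$.

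Comparing with the Euler sequence, we obtain an identification $B(F)=S^1(F)^j\oplus F^m$ such that, for $0\neq z\in\mathbb C^2$,
$$\mathcal B_z=\bigoplus_i\big(Oz+t^{a_i}S^1(O)\big)\oplus O^m.$$
The lattice $\mathcal E_\sigma\subset\Lambda$ is spanned by the $z^2\otimes\mathcal B_z$. Using $S^2\otimes S^1=S^3\oplus S^1$, we get
$$\mathcal E_\sigma=\bigoplus_i\big(S^3(O)\oplus t^{a_i}S^1(O)\big)\oplus S^2(O)^m.$$
Let $P=S^1\otimes\mathbb C^j\subset\mathcal E_y$ be the reduction of $\bigoplus t^{a_i}S^1(O)$. Then $E_z^+=z\otimes\mathbb C^j\subset P$. Put $a=\max a_i$.

**Step 2: lines of the Grassmannian.** We claim:

* (a) $e$ is injective on every $E_z$.
* (b) $g(v,v)\in O$ for every decomposable tensor $v\in\Lambda\subset(S^2\otimes B)(F)$.
* (c) The reductions of the decomposable $v\in\Lambda$ with $g(v,v)\in tO$ lie in a cone of dimension at most $q+1$ in $T_yX_0$.

The variety $X$ is obtained from $Gr(3,q+3)$ by blowing up the loci where the restricted quadratic form has rank $0$ and rank at most $1$. Let $M$ be the Plücker class and $\mathcal X\to\mathcal S$ its contraction.

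Take a linear space of the Grassmannian through $o$, defined over $F$. The normalization of its closure in $\mathcal S$ has a central fibre of degree one, which is a projective space by (F4). Rational curves of degree one on $S_0$ are immersed at a general point [Ke, Thm. 3.3]. So this projective space maps to $S_0$ immersively at the marked point.

Apply this to the $\mathbb P^q$ with tangent space $z^2\otimes B$. Distinct points of the quadric $K_y\cap\mathbb P(E_z)$ give distinct lines in the limit $\mathbb P^q$, hence distinct tangent directions. A nontrivial linear projection from a centre off a quadric is never injective on it. This proves (a).

Now apply it to the line with primitive tangent vector $v\in\Lambda$. The discriminant of the restricted quadratic form gives a section $\delta$ of $M^2$ on $\mathcal S$ with $\delta(y)\ne0$. In the standard affine parameter of the line, $\delta$ is proportional to $1+s^2g(v,v)$, after rescaling $g$ by a constant.

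The model of the line over $O$ has a coordinate $s/(1+\lambda s)$ with $\lambda\in F$. In this coordinate $\delta$ has coefficients in $O$ and unit constant term. The change of coordinate preserves the discriminant of a quadratic polynomial. This proves (b). It also shows that $g(v,v)$ is a unit exactly when $\delta$ has two distinct zeros on the limit line.

The limit line lifts to a free curve on $X_0$, which deforms to the strict transform of a line through a general point of $X$. Such a line is either a translate of some $C_v$ or misses both centres. So the lift lies either in $K_y$, of dimension $q-1$, or in one of finitely many $(q+1)$-dimensional families of curves through $y$ that miss the exceptional divisors.

Away from those divisors, $\{\delta=0\}$ is reduced on $X_0$ by §2.2. A general free curve meets a reduced divisor transversally. As $y$ is general, the limit lines on which $\delta$ has a double zero form a family of dimension at most $q$. This proves (c).

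**Step 3: $\kappa+a\le0$.** Suppose not. Fix a basis $\epsilon_1,\epsilon_2$ of $\mathbb C^2$ and put $z=\epsilon_1+\zeta\epsilon_2$. For $\lambda\in\mathbb C$ and $b\in\mathcal B_z$, the decomposable tensor
$$v=(z^2+\lambda t^a\epsilon_2^2)\otimes b\in\mathcal E_\sigma$$
has $g(v,v)\in t^{a+\kappa}O\subset tO$. Its reduction in $T_yX_0$ is
$$e\big(u+\lambda\,\epsilon_2\otimes\pi(u)\big).\tag{2}$$
Here $u\in E_z$ is the reduction of $z^2\otimes b$. The linear map $\pi:E_z\to\mathbb C^j$ records, up to a constant, the coefficients of $z$ in the blocks with $a_i=a$. It vanishes on $E_z^+$, and its image is nonzero and independent of $z$.

By (a), $e(E)$ is a subbundle of $T_yX_0\otimes\mathcal O_{\mathbb P^1}$. Let $\psi:E_z\to T_yX_0/e(E_z)$ be its derivative with respect to $\zeta$, and put $\nu(u)=z\otimes\pi(u)$. Then $\nu^2=0$, and $\psi\nu(u)$ is the class of $e(\epsilon_2\otimes\pi(u))$.

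By (c), the differential of (2) in $(\zeta,u,\lambda)$ has rank at most $q+1$. At $\lambda=0$, this says that $\psi(u)$ and $\psi\nu(u)$ are linearly dependent for all $u$.

Fix $0\neq f\in\operatorname{im}\pi$. The vector $x=e(\epsilon_2\otimes f)$ is nonzero by (a). Since $E$ has no sections, $x\notin e(E_z)$ for general $z$. So $\psi\nu\ne0$, and $\nu^2=0$ shows that $\psi$ and $\psi\nu$ are not proportional. Two pointwise dependent linear maps that are not proportional have a common one-dimensional image. Thus $e(E_z)+\mathbb Cx$ is stable under differentiation in $\zeta$. It is therefore constant, and $\dim W_y=q+1$.

The irreducible cone $e(\hat K_y)$ is then a hypersurface spanning $W_y$. By [HM98, Prop. 10], each component $\eta\in\bigwedge^2W_y^*$ of the Frobenius tensor of $W$ satisfies $\eta(v,w)=0$ whenever $v$ is on the cone and $w$ is tangent at $v$. Differentiating shows that the tangent hyperplanes are isotropic for $\eta$.

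A nonzero $\eta$ would thus be of the form $l\wedge l'$, with $l/l'$ constant on the cone. This is impossible because the cone spans $W_y$. So $W$ is integrable of rank $q+1<3q$, contradicting Lemma 4.1.

**Step 4: discriminants.** Put
$$B'=\bigoplus_i t^{a_i}S^1(O)\oplus O^m,\qquad B''=\{b\in B(F):\epsilon_1\epsilon_2\otimes b\in\Lambda\}.$$
Then $B'\subset B''$, and $B'$ has colength $\sum a_i$ in $\mathcal B_z$. By (b), $h$ is integral on $B''$. Taking the valuation of its discriminant, and using Step 3 and $q=2j+m$, we get
$$0\le q\kappa+2\sum a_i-2\operatorname{length}(B''/B')\le-(2j+m)a+2ja\le0.$$
So $m=0$, $\kappa=-a<0$ and $B''=B'$. The last equality says that $e$ is injective on the reduction of $\epsilon_1\epsilon_2\otimes B'$. This reduction is $P=E_z^+\oplus E_w^+$. ∎

## 6. The VMRT does not jump

From now on $\Lambda=\mathcal E_\sigma$. The exponential map of $\nabla$ identifies a neighbourhood of $(0,0)$ in the vector bundle $\Lambda\to\Delta$ with a neighbourhood of $y$ in $\mathcal X$. Together with (F3), this gives the following.

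**Lemma 6.1.**

1. *An automorphism of $(X,o,\nabla)$ that preserves $\Lambda$ extends to $\mathcal X$.*
2. *If $\Lambda=\mathfrak p(O)$, then $X_0\cong X$.*
3. *Suppose $\Lambda=\bigoplus t^c\mathfrak p_c(O)$ for a grading $\mathfrak p=\bigoplus\mathfrak p_c$. Then the rotations $r_\zeta(x,t)=(x,\zeta t)$ of $X\times\Delta^*$, with $|\zeta|=1$, extend to a circle action on $\mathcal X$. In exponential coordinates on $X_0$, $r_\zeta$ acts on $\mathfrak p_c$ by $\zeta^{-c}$.*

**Proposition 6.2.** *In cases* (C) *and* (Q) *as well, $(K_y,L)\cong(Z,\mathcal O(1))$.*

*Proof.* Since $g$ is holomorphic, formula (1) shows that $h$ is a holomorphic section of $\mathcal B^*\boxtimes\mathcal B^*$ on $\mathbb P^1\times\mathbb P^1\times\Delta$. In case (Q) this gives $\kappa\ge0$, so $j=0$ by Lemma 5.4.

In case (C), suppose $k>0$. At $t=0$, the section $h$ vanishes on $\mathcal O(k)\boxtimes\mathcal B_0$ for degree reasons. So $g$ is degenerate on $T_yX_0$. We use fixed loci to show that it is nondegenerate.

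*An involution.* The summand $\mathcal O(-k)$ lifts, giving an extension $0\to\mathcal O(-k)\to\mathcal B\to\mathcal O(k)\to0$. Its class is a binary form of degree $2k-2\le2$ over $O$. When $k=2$, diagonalize it by $SL_2(O)$.

Then $J=\operatorname{diag}(i,-i)$ multiplies the class by $(-1)^{k-1}$. So $J$ lifts to $\mathcal B$, once its action on the quotient is twisted by this sign. On the fibre over a fixed point, the ratio of the two eigenvalues is $(-1)^k(-1)^{k-1}=-1$.

After changing the trivialization by $H(F)$, the resulting automorphism of $\mathcal K_\sigma$ is therefore induced by
$$\iota=(J,J)\in H=(SL_2\times SL_2)/\{\pm1\}.$$
This involution preserves $\Lambda$ up to a power of $t$, hence preserves $\Lambda$. So it acts on $\mathcal X$. Let $\mathcal Y\to\Delta$ be the component of its fixed locus containing $\sigma$. It is a smooth family of fourfolds.

*Its fixed locus.* The imaginary octonions split under $\iota$ as $V_+\oplus V_-$, of dimensions $3$ and $4$. The cross product $\bigwedge^2V_-\to V_+$ is the projection onto one of the two three-dimensional summands of $\bigwedge^2V_-$. The general fibre $Y$ of $\mathcal Y$ is the closure of the set of associative $3$-planes $\Pi\oplus(\Pi\times\Pi)$, for $\Pi\in Gr(2,V_-)$.

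Thus $Y$ is the graph of the projection $Q^4\dashrightarrow\mathbb P(V_+)$, that is, the blow-up of $Q^4$ along a smooth conic. Let $D$ be the exceptional divisor. The Plücker class restricts to $M=\mathcal O_{Q^4}(2)-D$, so $-K_Y=2M$ and $M^4=22$.

It follows that $Y_0$ is a Fano fourfold of index two, Picard number two and degree $22$. By the classification of Mukai and Wiśniewski [Mu, W90], $Y$ is the only such fourfold. Hence $\mathcal Y\cong Y\times\Delta$.

The group $\operatorname{Aut}^0(Y)=SO_3\times SO_3$ is induced by the centralizer of $\iota$ in $G_2$. So the boundary and the metric $g|_Y$ are constant in this trivialization too. As $y$ is not in the closure of the boundary, $g$ is nondegenerate on $T_yY_0$, the $+1$ eigenspace of $\iota$.

The same argument applies to the conjugate involution $(J,-J)$, which acts on $\mathfrak p$ as $-\iota$. So $g$ is also nondegenerate on the $-1$ eigenspace of $\iota$. The two eigenspaces are orthogonal, so $g$ is nondegenerate on $T_yX_0$, a contradiction. ∎

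## 7. Reduction to a toric subfamily

We now know that $\mathcal K_\sigma\cong Z\times\Delta$. So $\Lambda=\gamma\,\mathfrak p(O)$ for some $\gamma\in\operatorname{Aut}^0(\hat Z)(F)$.

**Lemma 7.1.** *After base change and a change of trivialization by $H(F)$, either $\Lambda=\mathfrak p(O)$ or the following holds. There are a grading with $\Lambda=\bigoplus t^c\mathfrak p_c(O)$, a finite group $\Gamma$ of automorphisms of $(G,\theta)$, and an automorphism $s$ of $(G,\theta)$ normalizing $\Gamma$, such that:*

* *$\Gamma$ and $s$ preserve the grading, and $\mathfrak a=\mathfrak p^\Gamma$ is a Cartan subspace;*
* *$s|_{\mathfrak a}\ne1$, and there is a root of unity $\zeta$ such that $s$ acts on each $\mathfrak a\cap\mathfrak p_c$ by $\zeta^{-c}$.*

*Proof.* **Neither Hermitian nor CII.** From the list in §2.2, $\operatorname{Aut}^0(\hat Z)$ is the image of $H^0\times\mathbb C^*$, and the restricted root system is reduced. So we may assume $\Lambda=t^c\mathfrak p(O)$. If $c\ne0$, take $s=\theta$ and $\zeta=e^{\pi i/c}$.

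Fix a Cartan subspace $\mathfrak a$. Let $\Gamma$ consist of the elements $\exp(\pi i x)$, for $x\in\mathfrak a$ on which all restricted roots are integral. Each restricted root takes the value $1$ on some such $x$, so $\mathfrak p^\Gamma=\mathfrak a$.

In the two remaining cases, $\mathfrak a$ will have a basis of degrees $c_1,c_2,\dots$, not all zero. We put $\zeta=e^{\pi i/\gcd(c_i)}$. The numbers $\zeta^{-c_i}$ are then signs, not all $+1$.

**CII.** Here $\mathfrak p=\mathbb C^{2p}\otimes\mathbb C^{2q}$ and $\Lambda=\Lambda_1\otimes\Lambda_2$. By the normal form of alternating forms over $O$, we may assume
$$\Lambda_1=\bigoplus t^{a_i}P_i(O),\qquad\Lambda_2=\bigoplus t^{b_j}P'_j(O),$$
for orthogonal decompositions into symplectic planes. If $\Lambda\ne\mathfrak p(O)$, renumber so that $a_1+b_1\ne0$.

Let $\Gamma$ be induced by a product of quaternion groups: one acting diagonally on $P_i\oplus P_i'$ for each $i\le p$, and one acting on each remaining $P_j'$. Then $\mathfrak p^\Gamma$ is the standard Cartan subspace, with degrees $c_i=a_i+b_i$. Let $s$ act on $P_i$ by the sign $\zeta^{-c_i}$, and trivially on the $P'_j$.

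**Hermitian.** Here $H^0$ surjects onto each of $\operatorname{Aut}^0(\hat Z^\pm)$. Let $T\subset H^0$ be a maximal torus. By the Cartan decomposition of $H^0(F)$, we may assume $\Lambda=t^{\mu}\mathfrak p^+(O)\oplus t^{-\mu}\mathfrak p^-(O)$ for a cocharacter $\mu$ of $T$. For each root $\beta$ of $\mathfrak p^+$, both $e_\beta$ and $e_{-\beta}$ then have degree $\langle\mu,\beta\rangle$.

If $\mu\ne0$, this degree is nonzero for some long root $\beta_1$ of $\mathfrak p^+$. Complete $\beta_1$ to a Harish-Chandra system $\beta_1,\beta_2,\dots$ of strongly orthogonal long roots, and put $c_i=\langle\mu,\beta_i\rangle$. Choose $s\in T$ of finite order with $\beta_i(s)=\zeta^{-c_i}$.

Let $\Gamma$ be generated by the Chevalley involution $e_\alpha\mapsto-e_{-\alpha}$ and the $N$-torsion of $\bigcap\ker\beta_i$, for $N$ sufficiently divisible. The only roots in $\sum\mathbb Z\beta_i$ are the $\pm\beta_i$. So $\mathfrak p^\Gamma=\bigoplus\mathbb C(e_{\beta_i}-e_{-\beta_i})$, which is a Cartan subspace. Finally, $s$ normalizes $\Gamma$ because $s^2\in\Gamma$. ∎

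**Proof of Theorem B, and of Theorem A outside type $A$.** By Lemma 6.1(2), it suffices to exclude the second alternative of Lemma 7.1. In that alternative $\Gamma$, $s$ and the circle all act on $\mathcal X$, by Lemma 6.1.

Let $\mathcal Y$ be the component of $\mathcal X^\Gamma$ containing $\sigma$. It is smooth and projective over $\Delta$, has connected fibres, and is stable under $s$ and the circle. Its general fibre is the smooth toric variety $Y=\overline{\exp(\mathfrak a)\,o}$.

On $Y_0$, the automorphisms $s$ and $r_\zeta$ agree near $y$, hence everywhere. So $s|_{Y_0}$ is homotopic to the identity. Therefore $s$ acts trivially on $H^2(Y_0,\mathbb Z)\cong\operatorname{Pic}Y$.

Since $s|_{\mathfrak a}\ne1$, it moves some toric boundary divisor $D$ of $Y$. Then $D-sD$ is the divisor of a character $\chi$. So $\chi$ is nonzero on exactly two rays of the fan of $Y$.

The set of rays is stable under the little Weyl group and under $-1$. If $X$ is wonderful, it contains the fundamental coweights, by the local structure theorem of [DP]. We may assume that $\chi$ is dominant. As the root system is irreducible of rank at least two, $\chi$ is positive on every fundamental coweight, so it is nonzero on at least four rays. If $X=CG$, any Weyl orbit of rays spans at least three lines in the plane, so again $\chi$ is nonzero on at least four rays. This is a contradiction. ∎

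## 8. Type $A$

This case needs only a direct argument, in the spirit of the treatment of $PGL_n$ in [FL]. Here $X$ is obtained from a projective space $\mathbb P(V)$ by blowing up a linearly normal, nondegenerate subvariety $\Sigma$ and its successive secant varieties. The variety $\Sigma$ is $v_2(\mathbb P^r)$, $Gr(2,2r+2)$ or $E_6/P_1$. The rational curves of least degree through $o$ are the lines joining $o$ to $\Sigma$ [BKP]. The construction at the start of §3 applies, and $\mathcal K_\sigma\cong\Sigma\times\Delta$ by Hwang–Mok.

Let $M$ be the hyperplane class, and let $D$ be the exceptional divisor over $\Sigma$, with closure $\mathcal D\subset\mathcal X$. By (F1), (F2) and (F4), $M$ defines a fibrewise birational morphism $\phi:\mathcal X\to\mathbb P^n\times\Delta$, where $n=\dim X$.

Each curve of $\mathcal K_\sigma$ meets $\mathcal D$ exactly once. Taking the image of this point gives a morphism $\Sigma\times\Delta\to\mathbb P^n\times\Delta$ whose image is $\phi(\mathcal D)$. It is induced by a linear map $\gamma:V(O)\to O^{n+1}$ that is invertible over $F$.

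Suppose $\gamma(0)$ is singular. Then the reduced divisor $D_0$ maps into a hyperplane, so $M-D$ is effective on $X_0$. By (F1) it is effective on $X$, which is false because $\Sigma$ spans $\mathbb P(V)$.

So $\gamma$ is invertible over $O$, and it trivializes the pair $(\mathbb P^n\times\Delta,\phi(\mathcal D))$. The group $\operatorname{Aut}(\mathbb P(V),\Sigma)$ acts on $X$, so this trivialization lifts to $\mathcal X\setminus X_0\cong X\times\Delta^*$. The lift is a local biholomorphism at a general point of $X_0$. By (F3), $X_0\cong X$. This completes the proof of Theorem A. ∎
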